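\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Every mass ratio lies in the Newhouse domain of parabolic infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The parabolic orbits of the restricted planar circular 3-body problem form the invariant manifolds of a degenerate saddle $O$ at infinity. For large Jacobi constant, Garrido, Mart\'in and Paradela, and Gorodetski and Kaloshin, found a Newhouse domain associated to $O$: an open set of mass ratios accumulating at zero.

We prove that this domain is the whole interval $(0,1/2]$. For every mass ratio and every Jacobi constant above a fixed threshold, a basic set homoclinically related to $O$ has a persistent quadratic tangency. It unfolds generically with the Jacobi constant, and with the mass ratio outside a finite set. Consequently, unbounded families of elliptic islands and oscillatory sets of full Hausdorff dimension occur for residual parameters in the whole range. We also bound the dimension from below at every parameter, and we treat the Sitnikov problem for all small eccentricities.
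\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic set of a surface diffeomorphism can have a homoclinic tangency that survives every small perturbation. Newhouse discovered this phenomenon \cite{N}, and Duarte established it for area preserving families \cite{D2}. The parameter regions where it occurs are called \emph{Newhouse domains}. They are usually found by unfolding a single tangency and renormalizing near it. This produces small open sets, and it does not decide whether a prescribed parameter belongs to one of them. The standard map is a notable exception: Duarte showed that all its large parameters do \cite{D1}.

In Celestial Mechanics the known examples come from renormalization. Baldom\'a, Giralt and Guardia found Newhouse domains near the Lagrange point $L_3$ \cite{BGG}. Garrido, Mart\'in and Paradela \cite{GMP} found one associated to parabolic infinity. It is an open set of mass ratios obtained from a sequence of tangencies at $\mu_n\to0$. Gorodetski and Kaloshin \cite{GK}, whose manuscript has circulated since 2012, prove the same result. For each fixed mass ratio they also construct an unbounded open set of such Jacobi constants. Tangencies of higher order in models with more primaries are studied in \cite{GM}.

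Our main result, Theorem~\ref{thm:main}, replaces these open sets by the entire parameter range. Theorems~\ref{thm:res}, \ref{thm:islands} and~\ref{thm:dim} describe the consequences for elliptic islands and oscillatory motions.

\subsection{The return map on a level of the Jacobi constant}
Let the primaries have masses $1-\mu$ and $\mu\in(0,1/2]$. In rotating polar coordinates $(r,\phi)$, with momenta $(y,G)$, the massless body is governed by
\[
\mathcal J=\frac{y^2}{2}+\frac{G^2}{2r^2}-\frac1r-G-U,\qquad
U=\frac{1-\mu}{|re^{i\phi}+\mu|}+\frac{\mu}{|re^{i\phi}-1+\mu|}-\frac1r .
\]
We work on the level $\mathcal J=-J$ with $J$ large. The sign is that of \cite{GMS,GK}: the classical Jacobi constant is $2J$, and parabolic orbits have $G\approx J$. Near these orbits $\dot\phi<0$, so the return to $\{\phi=0\}$ defines a map $P_{\mu,J}$ which preserves $dr\wedge dy$.

\subsection{Tangencies associated to the saddle at infinity}
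In McGehee's compactification \cite{McG}, the point $r=\infty$, $y=0$ is a fixed point $O$ of $P_{\mu,J}$ with identity linear part. The parabolic orbits form its invariant manifolds $W^{s,u}(O)$. A basic set $\Lambda$ is \emph{homoclinically related} to $O$ if $W^u(\Lambda)$ meets $W^s(O)$ transversally and $W^s(\Lambda)$ meets $W^u(O)$ transversally. By a \emph{parameter line} we mean a set $(0,1/2]\times\{J\}$ or $\{\mu\}\times[J_0,\infty)$ in the $(\mu,J)$ plane.

\begin{thm}\label{thm:main}
There is $J_0$ such that, for every $\mu\in(0,1/2]$ and every $J\ge J_0$, the map $P_{\mu,J}$ has a basic set $\Lambda$, homoclinically related to $O$, with the following properties.
\begin{itemize}
\item[(a)] $\Lambda$ has an orbit of quadratic homoclinic tangency, and so does its continuation to every nearby parameter.
\item[(b)] The tangency unfolds generically with $J$.
\item[(c)] For each $J$ and all but finitely many $\mu$, the set $\Lambda$ and the tangency can be chosen so that it unfolds generically with $\mu$.
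\end{itemize}
Moreover, on each parameter line, $W^u(O)$ and $W^s(O)$ have a generically unfolding quadratic tangency for a dense set of parameters.
\end{thm}

The proof uses neither renormalization nor thickness. We derive the \emph{Kepler map}, which sends one pericenter passage to the next, with errors that are small compared with the exponentially small splitting of $W^{s,u}(O)$. This map is familiar from the study of comets \cite{Pe,CV} and is close to the return maps of Alekseev and Moser \cite{Al,Mo}. At energies comparable to the splitting it is near an anti-integrable limit in the sense of \cite{AA}. We then construct a tangency by choosing its future and past itineraries one symbol at a time, alternately. The inductive hypothesis is an explicit recurrent set of relative positions, an idea due to Moreira and Yoccoz \cite{MY}. Our only input on the splitting is the formula of Guardia, Mart\'in and Seara \cite{GMS}.

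Let $H(O)$ be the closure of the set of transverse homoclinic points of $O$. Let $OS$ be the set of points of $\{\phi=0\}$ with $\liminf r<\limsup r=\infty$ in both time directions. The next statement is proved in \cite{GMP,GK} for residual subsets of the open sets described above. Here it holds on the whole line.

\begin{thm}\label{thm:res}
Every parameter line contains a residual subset on which
\begin{itemize}
\item $H(O)$ contains basic sets of Hausdorff dimension arbitrarily close to $2$;
\item every point of $H(O)$ is accumulated by generic elliptic periodic points;
\item $\dim_H OS=2$.
\end{itemize}
\end{thm}

Since $J$ is a first integral, we obtain a statement with no exceptional masses.

\begin{thm}\label{thm:islands}
Fix any $\mu\in(0,1/2]$. For every $J\ge J_0$, each point of $H(O)$ is accumulated by generic elliptic periodic orbits of the flow, with Jacobi constants tending to that of the point. Every interval in $[J_0,\infty)$ contains a level on which the elliptic islands form an unbounded set.
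\end{thm}

\subsection{The dimension of oscillatory motions}
Oscillatory motions exist for every $\mu$ \cite{GMS}, but the dimension estimates of \cite{GK} concern special open or residual sets of parameters. Our construction gives a bound at each parameter.

\begin{thm}\label{thm:dim}
There is $C>0$ such that, for all $\mu\in(0,1/2]$ and $J\ge J_0$,
\[
\min\{\dim_H\Lambda,\ \dim_H OS\}\ge 2-\frac{C}{J^3+|\log\mu|}.
\]
\end{thm}

\begin{rem}
We do not remove the finite set in Theorem~\ref{thm:main}(c). The leading term of the splitting is stationary in $\mu$ at $\mu=(3-\sqrt3)/6$, so this would require finer information. We also do not decide whether Theorem~\ref{thm:res} holds on a set of positive Lebesgue measure, a question raised in \cite{GMP}.
\end{rem}

\subsection{The Sitnikov problem}
Here a massless body moves on the symmetry axis of two equal primaries whose orbits have eccentricity $e$. We identify orbits that are mirror images in the plane of the primaries. Newhouse domains accumulating at $e=0$ appear in \cite{GMP,GK}.

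\begin{thm}\label{thm:sit}
There is $e_0>0$ such that, for every $e\in(0,e_0)$, the Sitnikov problem has a basic set homoclinically related to infinity, with a persistent quadratic tangency that unfolds generically with $e$. This set and $OS$ have dimension at least $2-C/|\log e|$. The first two items of Theorem~\ref{thm:res} hold on a residual subset of $(0,e_0)$.
\end{thm}

\subsection{Organization of the article}
Section~\ref{sec:outline} states four propositions and deduces Theorems~\ref{thm:main}--\ref{thm:islands} from them. Section~\ref{sec:kepler} constructs the Kepler map. Section~\ref{sec:basic} constructs the basic set and proves Theorem~\ref{thm:dim}. Section~\ref{sec:tang} produces the tangencies. Appendix~\ref{app:split} contains the splitting estimates, and Appendix~\ref{app:sit} proves Theorem~\ref{thm:sit}.

\section{Outline of the proof}\label{sec:outline}
Constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute unless we say otherwise.

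\subsection{Reduction to a Kepler map}
Consider the compact family of functions
\begin{equation}\label{eq:phi0}
\varphi_0(x)=\pm(\alpha_1\sin x+\alpha_2\sin2x),\qquad \alpha_1,\alpha_2\ge0,\qquad \max_{[0,\pi/2]}|\varphi_0|=1 .
\end{equation}
Since $\varphi_0'$ is monotone on $[0,\pi/2]$, there is a point $c$ with $\pi/4\le|c|\le\pi/2$ such that
\[
\varphi_0(c)=1,\qquad \varphi_0'(c)=0,\qquad \varphi_0''(c)\le-1,
\]
and $\varphi_0'\ne0$ on $(-|c|,|c|)$. Put
\[
W=\{|x|\le|c|:|\varphi_0(x)|\le0.8\},\qquad X=[-4,4],\qquad \Omega=\{|\re x|<5,\ |\im x|<1\}.
\]
Given $\eps>0$, define for $k\in\mathbb N$
\[
w_k=-\frac{k^{-2/3}}{2\eps},\qquad \beta_k=\frac{k^{-5/3}}{6\pi\eps}\asymp\eps^{3/2}|w_k|^{5/2}.
\]
A \emph{symbol} is an integer $k$ with $w_k\ge-3/2$. Symbols satisfy $k\gtrsim\eps^{-3/2}$.

\begin{defn}
An analytic area preserving map $F$, defined on an open subset of the cylinder with coordinates $(x,\eta)$, is a \emph{Kepler map of type} $(\varphi_0,\eps,\delta)$ if, for every symbol $k$ and all $x,\bar x\in X$,
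\begin{equation}\label{eq:F}
F\big(x,\ p_k(x,\bar x)\big)=\big(\bar x,\ \varphi(\bar x)+p_k(-\bar x,-x)\big).
\end{equation}
Here $\varphi$ is odd and $2\pi$-periodic. The functions $\varphi$ and $p_k$ extend holomorphically to $\Omega$ and $\Omega^2$, where
\begin{itemize}
\item[(K1)] $|\varphi-\varphi_0|\le\delta$;
\item[(K2)] $|p_k-w_k|\le\delta|w_k|$ and $|\partial_2p_k-\beta_k|\le\delta\beta_k$;
\item[(K3)] $p_k(x,\pi)=p_{k+1}(x,-\pi)$.
\end{itemize}
\end{defn}

Formula \eqref{eq:F} is reversible under the involution $\iota(x,\eta)=(-x,\eta-\varphi(x))$.

\begin{prop}\label{prop:kepler}
For $J$ large and $\mu\in(0,1/2]$, the return map to the pericenter section is, in suitable coordinates, a Kepler map of type $(\varphi_0,\eps,\delta_J)$, where
\[
\delta_J\asymp J^{-1/8},\qquad \log(1/\eps)\asymp J^3+|\log\mu| .
\]
The circles $\{\eta=0\}$ and $\{\eta=\varphi(x)\}$ are cross sections of $W^s(O)$ and $W^u(O)$. An excursion with symbol $k$ reaches the distance $r\asymp k^{2/3}$.

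If $\eps$ is kept fixed and the parameters are moved, then $\varphi$ and $p_k$ vary holomorphically. In the following three situations (K2) still holds with $\delta_J$, and $\zeta_0>0$ is an absolute constant.
\begin{itemize}
\item[(i)] If $J$ is replaced by $J+\zeta J^{-2}$, with $\zeta\in\mathbb C$ and $|\zeta|\le\zeta_0$, then
\[
\varphi=\pm(\alpha_1e^{-\zeta}\sin x+\alpha_2e^{-2\zeta}\sin2x)+O(\delta_J).
\]
\item[(ii)] There is $\mu_*(J)>0$ such that, if $\mu\le\mu_*(J)$ is replaced by $(1+\zeta)\mu$ with $|\zeta|\le\zeta_0$, then $\varphi=(1+\zeta)\varphi_0+O(\delta_J)$.
\item[(iii)] Given a small $s_0>0$, for $J$ large and every $\mu$ there is $\mu_1\in(0,\mu)$ such that, for $\mu'\in[\mu_1,\mu]$,
\[
\varphi=\varphi_0+s(\mu')\sin x+O(\delta_J),\qquad |s(\mu')|\le s_0,\qquad |s(\mu_1)|=s_0 .
\]
\end{itemize}
\end{prop}

\subsection{Symbolic dynamics}
From now on $\delta$ is a small absolute constant and $\eps$ is sufficiently small. A finite or infinite sequence of symbols is \emph{admissible} if $|w_{k_n}-w_{k_{n-1}}|\le0.7$ for all $n$. We allow a sequence to terminate with the extra symbol $\infty$, for which $w_\infty=\beta_\infty=p_\infty=0$. Put
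\[
\mathcal A=\{k:-3/2\le w_k\le-\eps\},\qquad \Omega'=\{|\re x|\le9/2,\ |\im x|\le1/2\}.
\]

\begin{prop}\label{prop:basic}
Each admissible sequence $\omega=(k_0,k_1,\dots)$ determines a holomorphic function $S_\omega$ on $\Omega'$, with $|S_\omega-w_{k_0}|\le\delta|w_{k_0}|$, whose graph over $X$ consists of points with forward itinerary $\omega$. If two sequences share their first $n$ symbols, their functions differ by $O(2^{-n})$. The functions $S_\omega$ are defined, with the same estimates, for non-real data satisfying (K1)--(K2), and they depend holomorphically on parameters.

The two-sided admissible sequences in $\mathcal A$ code a basic set $\Lambda$. For $\omega$ in $\mathcal A$, the graph of $S_\omega$ is a piece of $W^s(\Lambda)$. In the setting of Proposition~\ref{prop:kepler}, $\Lambda$ is homoclinically related to $O$, and it contains a fixed point $Q$ whose homoclinic class is $H(O)$.
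\end{prop}

\subsection{Homoclinic tangencies and their unfolding}
By reversibility, the graph of $\varphi(x)+S_{\omega'}(-x)$ is an unstable curve. Its height over the stable curve of $\omega$ is
\begin{equation}\label{eq:D}
D(x)=\varphi(x)+S_{\omega'}(-x)-S_\omega(x)=\varphi(x)+w_{k_0'}-w_{k_0}+O(\delta).
\end{equation}
Fix a small interval $I_c$ centered at $c$. By Cauchy estimates, $D$ has a unique critical point in $I_c$, which is a nondegenerate maximum. We put
\[
\Delta(\omega,\omega')=\max_{I_c}D .
\]
A zero of $\Delta$ is a quadratic tangency. It unfolds generically with a parameter $\lambda$ exactly when $\partial_\lambda\Delta\neq0$.

\begin{prop}\label{prop:tang}
For every Kepler map of type $(\varphi_0,\eps,\delta)$ there are admissible sequences $\omega,\omega'$ in $\mathcal A$ with $\Delta(\omega,\omega')=0$.
\end{prop}

\begin{prop}\label{prop:unfold}
Let the data of a Kepler map depend holomorphically on $\lambda$ near $\lambda_0\in\mathbb R$, be real for real $\lambda$, and satisfy (K1)--(K3) with fixed $\varphi_0$ and $\eps$. Let $(\omega,\omega')$ be the pair constructed at $\lambda_0$ in Proposition~\ref{prop:tang}, and suppose that $\Delta_\lambda(\omega,\omega')\not\equiv0$. Then for every real $\lambda\ne\lambda_0$ close to $\lambda_0$, some pair in $\mathcal A$ has $\Delta_\lambda=0$ and $\partial_\lambda\Delta_\lambda\ne0$.
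\end{prop}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $J_0$ so large that $\delta_J\ll\delta$. The orbits we use stay in the region where $\dot\phi<0$. Hence basic sets, tangencies and dimensions transfer from $F$ to $P_{\mu,J}$ along the flow.

Conditions (K1)--(K3) hold at nearby parameters with the same $\varphi_0$ and $\eps$. Propositions~\ref{prop:kepler}--\ref{prop:tang} therefore give (a).

For (b), shrink $\zeta_0$ so that (K1) holds in case (i). The error in \eqref{eq:D} is then holomorphic in $\zeta$ and of size $O(\delta_J)$. The critical point of $D$ at $\zeta=0$ is $c+O(\delta_J)$. By Cauchy estimates,
\[
\partial_\zeta\Delta|_{\zeta=0}=-(\alpha_1\sin|c|+2\alpha_2\sin2|c|)+O(\delta_J)\le-1+O(\delta_J)<0 .
\]

For (c), the same argument with (ii) gives $\mu\,\partial_\mu\Delta=1+O(\delta_J)$ when $\mu\le\mu_*(J)$. For any other $\mu$, apply (iii) with $s_0=\delta/10$. The function $\Delta(\omega,\omega')$ is analytic on $[\mu_1,\mu]$. Since $|\sin x|\ge1/2$ on $I_c$, its values at the two endpoints differ by at least $s_0/2-O(\delta_J)>0$. So it does not vanish identically near $\mu$. By Proposition~\ref{prop:unfold}, a punctured neighborhood of $\mu$ contains no exceptional value. Compactness of $[\mu_*(J),1/2]$ gives (c).

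Finally, take a simple zero of $\lambda\mapsto\Delta_\lambda(\omega,\omega')$ on a parameter line. Keep the first $n$ symbols of both sequences and continue them admissibly, either to the symbol $\infty$ or to the itinerary of $Q$. As $n\to\infty$, the resulting functions $D$ converge uniformly on a complex neighborhood in $(x,\lambda)$. Hence the simple zero persists. Generically unfolding quadratic tangencies of $O$, and also of $Q$, are therefore dense. \qed

\subsection{Proof of Theorems~\ref{thm:res} and~\ref{thm:islands}}
We use three known results. In the first two, an analytic area preserving family unfolds generically, at $\lambda_0$, a quadratic homoclinic tangency of a periodic saddle $Q$.
\begin{itemize}
\item[(G)] For each $m$, there is an open set of parameters accumulating at $\lambda_0$ for which $Q$ belongs to a basic set of dimension greater than $2-1/m$. See \cite[Theorem 4]{Go}, and \cite[\S1.5, Step 6]{GK} for the local form.
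\item[(MR)] There are parameters $\lambda_n\to\lambda_0$ with generic elliptic periodic points converging to the point of tangency \cite[Theorem A]{MR}.
\item[(GK)] If a basic set is homoclinically related to $O$, then $\dim_H OS$ is at least its dimension \cite[\S1.5, Steps 7--8]{GK}.
\end{itemize}
The Baire argument below follows \cite{Go}. Being residual is a local property, so we work on an interval where $Q$ has a continuation.

Generically unfolding tangencies of $Q$ are dense. By (G), for each $m$, the point $Q$ lies in a basic set of dimension greater than $2-1/m$ on an open dense set of parameters. This gives the first item, and (GK) gives the third.

For the second item, let $V$ belong to a countable basis of open sets. Let $\mathcal T_V$ be the open set of parameters for which $V$ contains a transverse homoclinic point of $Q$. Take a parameter in $\mathcal T_V$ with a generically unfolding tangency, and an arc of $W^s(Q)\cap V$ transverse to $W^u(Q)$. By the inclination lemma with parameters \cite{PT}, preimages of this arc converge to the stable arc that contains the tangency. The convergence is $C^2$ in the point and the parameter.

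Hence nearby parameters have a generically unfolding tangency whose orbit meets $V$. By (MR), the parameters for which $V$ contains a generic elliptic periodic point form an open dense subset of $\mathcal T_V$. Add the complement of $\overline{\mathcal T_V}$ to this subset and intersect over all $V$. On the resulting residual set, every $V$ that meets $H(O)$ contains a generic elliptic periodic point. This proves Theorem~\ref{thm:res}.

Transverse homoclinic points of $Q$ persist when $J$ varies, and $H(O)$ accumulates at $O$. So Theorem~\ref{thm:islands} follows from Theorem~\ref{thm:res} on the line $\{\mu\}\times[J_0,\infty)$. \qed

\section{Construction of the Kepler map}\label{sec:kepler}

\subsection{Keplerian elements}
Let $E=y^2/2+G^2/(2r^2)-1/r$ be the osculating energy. Let $u$ be the Keplerian time since pericenter, $\vartheta$ the true anomaly, and $t=\vartheta-\phi$. In these classical variables the symplectic form is $du\wedge dE-dt\wedge dG$, and $\mathcal J=E-G-U(r,\vartheta-t)$. For $E<0$ the period is $T(E)=2\pi(-2E)^{-3/2}$, and the two values $u=\pm T(E)/2$ describe the same point, the apocenter. Put
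\[
\rho(u)=J^2+|u|^{2/3}.
\]

\begin{lem}\label{lem:domain}
There is $c_0>0$ with the following property. Let $-J^{-3}\le E^\circ\le0$, let $u^\circ$ be real with $|u^\circ|\le T(E^\circ)/2$, and put $\rho=\rho(u^\circ)$. Then $r$ and $\vartheta$ are holomorphic on
\[
|u-u^\circ|\le c_0\rho^{3/2},\qquad |E-E^\circ|\le c_0/\rho,\qquad |G-J|\le c_0J,
\]
and there $|r|\asymp\rho$ and $|\im\vartheta|\le1$.
\end{lem}

\begin{proof}
Put $\nu^2=-2E$, $\mathsf e=(1+2EG^2)^{1/2}$ and $q=G^2/(1+\mathsf e)$. In terms of the Sundman time $\xi$,
\begin{gather*}
u=q\xi+\mathsf e\,\frac{\nu\xi-\sin\nu\xi}{\nu^3},\qquad r=q+\mathsf e\,\frac{1-\cos\nu\xi}{\nu^2},\\
re^{i\vartheta}=q-\frac{1-\cos\nu\xi}{\nu^2}+iG\,\frac{\sin\nu\xi}{\nu}.
\end{gather*}
The fractions are entire in $(\xi,\nu^2)$. At the real points under consideration $|\nu\xi|\le\pi$, so $r\asymp q+\xi^2\asymp\rho$.

The formulas are invariant under division of $(r,u,E,G,\xi)$ by $(\rho,\rho^{3/2},\rho^{-1},\rho^{1/2},\rho^{1/2})$. After this scaling the real points lie in a fixed compact set on which $\partial_\xi u=r\asymp1$. The implicit function theorem gives polydiscs of uniform size, and $\rho^{1/2}\ge J$.
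\end{proof}

The Legendre expansion of $U$ has no monopole or dipole term. It gives $|U|\lesssim|\mu|\rho^{-3}$ on these polydiscs, for $|\im t|\le10$ and complex $|\mu|\le1$. On smaller polydiscs we solve $G=J+E-U$ for $G$ by contraction. In this equation $J$ may be replaced by any complex $J'$ with $|J'-J|\le c_0J/4$, and all estimates of this section allow such complex parameters.

Hamilton's equations are $\dot u=1-\partial_EU$, $\dot E=\partial_uU$ and $\dot t=1+\partial_GU$. With $u$ as the independent variable, Cauchy estimates give
\begin{equation}\label{eq:ode}
\frac{dE}{du}=A,\qquad \frac{dt}{du}=1+B,\qquad |A|\lesssim|\mu|\rho^{-9/2},\qquad |B|\lesssim|\mu|\rho^{-2}.
\end{equation}
For $|\im t|\le9$, differentiation in $t$ preserves these bounds, and differentiation in $E$ multiplies them by $\rho$. The system is reversible under $(u,t)\mapsto(-u,-t)$. For $u\ge0$ we shall use
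\[
\int_u^\infty\rho^{-p}\asymp\rho(u)^{3/2-p}\quad(p>3/2),\qquad \int_0^u\rho^{-1}\lesssim\rho(u)^{1/2}.
\]

\subsection{From pericenter to apocenter}
Let $|\im x|\le3$, and let $E_*$ satisfy $\re T(E_*)\ge J^5$ and $|\im T(E_*)|\le8$. Put $u_*=T(E_*)/2$. On the segment $[0,u_*]$ consider
\begin{equation}\label{eq:bvp}
t(u)=x+u+\int_0^uB,\qquad E(u)=E_*-\int_u^{u_*}A .
\end{equation}
Use the norm $\sup|t-x-u|+\sup\rho|E-E_*|$. By \eqref{eq:ode}, on a small ball of fixed radius the right-hand side has size $O(1/J)$ and Lipschitz constant $O(1/J)$. So there is a unique solution in this ball, and it is holomorphic in the data. Define
\[
g(x,E_*)=E(0)-E_*,\qquad \tau(x,E_*)=t(u_*)-u_*-x=O(1/J).
\]
Both functions are $2\pi$-periodic in $x$.

The same contraction works on the ray $u_0+[0,\infty)$, with $t(u_0)=t_0$ and $E(\infty)=0$. Here $|\im t_0|\le4$, and $u_0$ ranges over
\[
\mathcal U=\{|\re u|\le LJ^3,\ |\im u|\le c_0J^3/4\},
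\]
where $L$ is a fixed large constant. The initial energy $E^s(u_0,t_0)$ is holomorphic and satisfies $|E^s|\lesssim|\mu|J^{-6}$. The graphs of $E^s$ and of $E^u(u,t)=E^s(-u,-t)$ are the pieces of $W^s(O)$ and $W^u(O)$ that follow the Keplerian parabola once.

\begin{lem}\label{lem:g}
We have $|\partial_Eg|\lesssim J^{-4}$ and $|g(x,E)-E^s(0,x)|\lesssim J^{-4}|E|$.
\end{lem}

\begin{proof}
Let $(t_1,E_1)$ be the derivative of the solution of \eqref{eq:bvp} with respect to $E_*$ at fixed $u$. It solves the linearized equation, with $t_1(0)=0$ and
\[
E_1(u_*)=1-\tfrac12AT'(E_*)=1+O(\rho(u_*)^{-2}).
\]
Let $M=\sup|E_1|$. Gronwall's inequality gives $|t_1|\lesssim\rho^{1/2}M$. Hence
\[
|E_1(u)-E_1(u_*)|\lesssim M\int_0^\infty(\rho^{-7/2}+\rho^{-4})\lesssim J^{-4}M .
\]
So $E_1=1+O(J^{-4})$, which is the first estimate.

Now let $\re T(E_*)\to\infty$ with $\im T(E_*)$ fixed. Every limit of the solutions solves the problem that defines $E^s$. By uniqueness, $g(x,E_*)\to E^s(0,x)$. Integrating $\partial_Eg$ along this path, whose length is $O(|E_*|)$, gives the second estimate.
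\end{proof}

\subsection{Proof of Proposition~\ref{prop:kepler}}
An excursion starts at a pericenter with $t=x$ and ends at the next one with $t=\bar x+2\pi k$. By reversibility, its second half is the reflection of the solution of \eqref{eq:bvp} starting at $-\bar x$. The two halves match at an apocenter of energy $E$ precisely when
\begin{equation}\label{eq:match}
T(E)+\tau(x,E)+\tau(-\bar x,E)=2\pi k+\bar x-x .
\end{equation}
Let $k\ge J^6$, and let $x,\bar x$ have real parts at most $6$ and imaginary parts at most $2$ in absolute value. A contraction in the variable $T$ solves \eqref{eq:match} and gives $T(E)=2\pi k+\bar x-x+O(1/J)$. On $\Omega^2$ it follows that
\[
E=-\tfrac12k^{-2/3}\big(1+O(1/k)\big),\qquad \partial_{\bar x}E=\frac{1+O(1/J)}{6\pi k^{5/3}} .
\]
In particular the apocenter distance is $\asymp k^{2/3}$. The solution is unchanged by $(x,\bar x)\mapsto(-\bar x,-x)$.

On the section $\{u=0\}$ use the coordinates $x=t$ and $\eta=(E-E^s(0,x))/\eps$, with $\eps$ as defined in Appendix~\ref{app:split}. With $E$ the solution of \eqref{eq:match}, put
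\[
p_k(x,\bar x)=\frac{E+g(x,E)-E^s(0,x)}{\eps},\qquad f(x)=E^u(0,x)-E^s(0,x),\qquad \varphi=\frac f\eps .
\]
Then \eqref{eq:F} holds, $\varphi$ is odd, and the invariant manifolds of $O$ meet the section as claimed. Property (K3) follows from \eqref{eq:match}. Lemma~\ref{lem:g} gives (K2) with error $O(1/J)$, also for complex parameters. Property (K1) and the formulas in (i)--(iii) are proved in Appendix~\ref{app:split}. \qed

\section{Construction of the basic set}\label{sec:basic}

\subsection{Stable curves and their widths}
By \eqref{eq:F}, the points $(x_n,p_{k_n}(x_n,x_{n+1}))$ form an orbit if and only if
\begin{equation}\label{eq:orbit}
\varphi(x_n)+p_{k_{n-1}}(-x_n,-x_{n-1})=p_{k_n}(x_n,x_{n+1}).
\end{equation}
This reads $\varphi_0(x_n)=w_{k_n}-w_{k_{n-1}}+O(\delta)$, with a holomorphic error. The function $\varphi_0$ is invertible on a fixed complex neighborhood of $W$. So, for an admissible pair of symbols and $x_{n\pm1}\in\Omega$, equation \eqref{eq:orbit} has a unique solution $x_n=h_n(x_{n-1},x_{n+1})$ in that neighborhood. For real data it lies in the interior of $W$. Differentiation gives
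\begin{equation}\label{eq:h}
\partial_1h_n=\frac{(1+O(\delta))\beta_{k_{n-1}}}{\varphi_0'(h_n)},\qquad
\partial_2h_n=\frac{(1+O(\delta))\beta_{k_n}}{\varphi_0'(h_n)} .
\end{equation}
Both derivatives are $O(\eps^{3/2})$. By Cauchy estimates, their logarithms and that of $\partial_2p_k$ are uniformly Lipschitz on $X^2$.

The system $x_n=h_n(x_{n-1},x_{n+1})$ is thus a contraction in the supremum norm on sequences in $\Omega'$. It has a unique solution on any interval of indices, once the values at the finite ends are prescribed. Two solutions satisfy
\begin{equation}\label{eq:contr}
|x_n-\tilde x_n|\le\tfrac14\big(|x_{n-1}-\tilde x_{n-1}|+|x_{n+1}-\tilde x_{n+1}|\big),
\end{equation}
so the influence of an end value decays at least like $2^{-\mathrm{distance}}$.

For an admissible $\omega=(k_0,k_1,\dots)$, solve with $x_0=x$ and put $S_\omega(x)=p_{k_0}(x,x_1)$. For an admissible word $v=(k_0,\dots,k_n)$, solve with $x_0=x$ and $x_{n+1}=\bar x$, and put $S_v(x,\bar x)=p_{k_0}(x,x_1)$. The first paragraph of Proposition~\ref{prop:basic} is now immediate. We define the \emph{width} of $v$ as $\sigma(v)=|\partial_2S_v(0,0)|$.

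\begin{lem}\label{lem:width}
On $X^2$ we have $|\partial_2S_v|\asymp\sigma(v)$, and the sign of $\partial_2S_v$ depends only on the length of $v$. Moreover
\[
\sigma(k)\asymp\beta_k,\qquad \sigma(vk)\asymp\sigma(v)\beta_k .
\]
In a holomorphic family, $|\partial_\lambda\log\sigma(v)|\le C(n+1)$, where $C$ depends on the family.
\end{lem}

\begin{proof}
We have $\partial_2S_v=\partial_2p_{k_0}(x,x_1)\,q_1\cdots q_n$, where $q_i=\partial_{\bar x}x_i/\partial_{\bar x}x_{i+1}$ satisfies
\[
q_0=0,\qquad q_i=\frac{\partial_2h_i}{1-q_{i-1}\partial_1h_i}.
\]
By \eqref{eq:h}, $|q_i|\asymp\beta_{k_i}$, and $q_i$ has the sign of $\varphi_0'(0)$.

For two choices of $(x,\bar x)$, inequality \eqref{eq:contr} gives $|x_i-\tilde x_i|\lesssim2^{-i}+2^{i-n}$. The numbers $d_i=|\log(q_i/\tilde q_i)|$, with $d_0=0$, satisfy
\[
d_i\le\tfrac12d_{i-1}+C\sum_{|j-i|\le1}|x_j-\tilde x_j| .
\]
Hence $\sum d_i\lesssim1$, which proves the first assertion.

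The formula for $\sigma(vk)$ follows from $S_{vk}(x,\bar x)=S_v(x,x_{n+1}(x,\bar x))$. For the last assertion, apply Cauchy estimates to the logarithm of each of the $n+1$ factors.
\end{proof}

Write $v^p$ for the word obtained by adding $p$ to the last symbol of $v$.

\begin{lem}\label{lem:shift}
The following hold uniformly on $X$.
\begin{itemize}
\item[(a)] If $\omega$ and $\tilde\omega$ both begin with $v$, then $|S_\omega-S_{\tilde\omega}|\lesssim\sigma(v)$.
\item[(b)] If $\omega$ begins with $v$ and $\tilde\omega$ begins with $v^1$, then $\pm(S_{\tilde\omega}-S_\omega)\asymp\sigma(v)$. The sign depends only on the length of $v$.
\end{itemize}
\end{lem}

\begin{proof}
We have $S_\omega(x)=S_v(x,\bar x)$ for some $\bar x\in W\subset[-\pi/2,\pi/2]$. This gives (a).

For (b), property (K3) gives $S_v(x,\pi)=S_{v^1}(x,-\pi)$, and $\sigma(v^1)\asymp\sigma(v)$. Integrate $\partial_2S_v$ from $\bar x$ to $\pi$, and then $\partial_2S_{v^1}$ from $-\pi$ to the point of $W$ that corresponds to $\tilde\omega$. The total length is between $\pi$ and $3\pi$.
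\end{proof}

\subsection{Proof of Proposition~\ref{prop:basic}}
Let $\Lambda$ be the set of points $(x_0,p_{k_0}(x_0,x_1))$ given by two-sided admissible sequences in $\mathcal A$. The strips $\{(x,p_k(x,\bar x)):x,\bar x\in W\}$ are pairwise disjoint by (K2)--(K3). So $F|_\Lambda$ is conjugate to a transitive subshift of finite type. An orbit that stays near $\Lambda$ solves \eqref{eq:orbit} for an admissible sequence in $\mathcal A$, with $x_n\in W$. By uniqueness it lies in $\Lambda$.

A tangent vector along an orbit of $\Lambda$ is a sequence with $\xi_n=\partial_1h_n\,\xi_{n-1}+\partial_2h_n\,\xi_{n+1}$. Any two consecutive terms are coordinates on the tangent plane. Both coefficients are at most $1/4$ in absolute value. Hence $|\xi_n|\ge|\xi_{n-1}|$ implies $|\xi_{n+1}|\ge3|\xi_n|$, and likewise in backward time. Thus $\Lambda$ is a basic set. By \eqref{eq:contr}, the graphs of the $S_\omega$ are stable curves.

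Let $\kappa$ be the symbol with $w_\kappa$ closest to $-1/2$, and let $Q$ be the fixed point with itinerary $\kappa\kappa\cdots$. The graph of $S_{\kappa\kappa\cdots}$ is $C^1$-close to $\{\eta=-1/2\}$. So it crosses $\{\eta=\varphi(x)\}\subset W^u(O)$ transversally over $W$. The involution $\iota$ gives the other intersection.

By the inclination lemma at $Q$, the manifold $W^s(O)$ accumulates in $C^1$ on compact pieces of $W^s(Q)$. Conversely, $S_{k\kappa\kappa\cdots}\to0$ in $C^1(X)$ as $k\to\infty$. So $W^s(Q)$ accumulates in $C^1$ on $\{\eta=0\}$, and hence on compact pieces of $W^s(O)$. The same holds for the unstable manifolds. Therefore the two homoclinic classes coincide. \qed

\subsection{Proof of Theorem~\ref{thm:dim}}
We insert long excursions at sparse times, as in \cite{GK}. Let
\[
\mathcal B=\{k:-1/2\le w_k\le-1/4\},\qquad N=\#\mathcal B\asymp\eps^{-3/2}.
\]
Consider the two-sided sequences with $k_n=\max\mathcal B+m$ when $n=\pm m^2$ and $m\ge1$, and with $k_n\in\mathcal B$ for all other $n$. They are admissible, and their orbits are oscillatory in both time directions. Give the free symbols independent uniform distributions, and push this measure to the section.

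By Lemma~\ref{lem:width}, $\sigma(k_0,\dots,k_n)\ge(CN)^{-n-o(n)}$ for an absolute constant $C$. Suppose that the futures of two points first differ at index $n$. By Lemma~\ref{lem:shift}(b), their stable graphs are at vertical distance at least $(CN)^{-n-o(n)}$ everywhere. These graphs are uniformly Lipschitz, so the same bound holds for the distance between the points. The same argument applies to the pasts.

Thus a ball of radius $(CN)^{-n}$ has measure at most $N^{-2n+o(n)}$. The mass distribution principle gives
\[
\dim_H OS\ge\frac{2\log N}{\log(CN)}\ge2-\frac{C'}{\log(1/\eps)} .
\]
Using sequences entirely in $\mathcal B$ gives the same bound for $\Lambda$. \qed

\section{Homoclinic tangencies at every parameter}\label{sec:tang}

Changing one symbol moves $\Delta$ in steps comparable to the width of the word that ends in this symbol. The available range is about $\eps^{-3/2}$ such steps. We keep the future and past widths separated by a factor of order $\eps^{3/4}$. Then the range on each side covers the error left by the other.

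Since $\Delta$ is the maximum of \eqref{eq:D}, both parts of Lemma~\ref{lem:shift} hold for $\Delta$, in each of its two arguments.

\subsection{The inductive step}
By Lemma~\ref{lem:width}, there is an absolute constant $C_1$ such that
\begin{equation}\label{eq:C1}
C_1^{-1}\le\frac{\sigma(v^pk)}{\sigma(v)\beta_k}\le C_1
\end{equation}
whenever the last symbols of $v$ and $v^p$ are within a factor $2$ of each other. Let $\kappa_+$ and $\kappa_-$ be the symbols whose values $w$ are closest to $-1/2$ and to $-\gamma$. Put
\[
b=(\beta_{\kappa_+}\beta_{\kappa_-})^{1/2}\asymp\eps^{3/2}.
\]
We fix the absolute constant $\gamma>0$ so small that $\beta_{\kappa_+}\ge C_1b$ and $\beta_{\kappa_-}\le b/C_1$.

A \emph{state of order $j$ with constant $R$} is a pair $(v_j,v_{j+1})$ of admissible words in $\mathcal A$ with the three properties below. The word of odd index is regarded as the beginning of $\omega$, and the other as the beginning of $\omega'$.
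\begin{itemize}
\item[(S1)] $R^{-1}\le\sigma(v_i)\,b^{-i/2}\le R$ for $i=j,j+1$.
\item[(S2)] The last symbol $k$ of each word satisfies $-0.55\le w_k\le-\eps^{1/2}$. If it is preceded by $k'$, then $|w_k-w_{k'}|\le0.65$.
\item[(S3)] $|\Delta|\le b^{j/2-3/4}$ for some pair of continuations.
\end{itemize}

\begin{lem}\label{lem:step}
Let $R$ be large, and let $\eps$ be small depending on $R$. For every state $(v_j,v_{j+1})$ there are an integer $|p|\le b^{-4/5}$ and a sign such that $(v_{j+1},v_j^p\kappa_\pm)$ is a state of order $j+1$ with the same constant.
\end{lem}

\begin{proof}
Symbols satisfy $k\gtrsim1/b$. So for $|p|\le b^{-4/5}$, adding $p$ changes $w_k$ and $\beta_k$ by a factor $1+O(b^{1/5})$. By (S2), all the words $v_j^p$ are admissible words in $\mathcal A$. Their widths are comparable to $b^{j/2}$, with constants depending on $R$.

Fix the continuation of $v_{j+1}$ given by (S3). Choose a continuation of each $v_j^p$, using the one in (S3) for $p=0$. By Lemma~\ref{lem:shift}(b), $\Delta$ is monotone in $p$, with increments comparable to $b^{j/2}$. At $p=0$ we have $|\Delta|\le b^{j/2-3/4}$. Hence, for some $|p|\le C_Rb^{-3/4}\le b^{-4/5}$,
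\[
|\Delta|\le C_Rb^{j/2}\le b^{(j+1)/2-3/4}.
\]
By Lemma~\ref{lem:shift}(a), after enlarging $C_R$ this holds for every continuation of $v_j^p$. This gives (S3) at order $j+1$.

Append $\kappa_+$ if $\sigma(v_j)\le b^{j/2}$, and append $\kappa_-$ otherwise. The new word $v_{j+2}$ is admissible and satisfies (S2). By \eqref{eq:C1},
\[
\sigma(v_{j+2})\,b^{-(j+2)/2}=\theta\,\sigma(v_j)\,b^{-j/2}.
\]
Here $1\le\theta\le C_2$ in the first case and $C_2^{-1}\le\theta\le1$ in the second, with $C_2$ absolute. So (S1) is preserved when $R\ge C_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tang}}
Choose $k_0$ with $\beta_{k_0}\asymp b^{3/2}$. Then $|w_{k_0}|\asymp\eps^{3/10}$. For $w_{k_0'}\in[-1.1,-0.9]$, take $\omega=(k_0,\kappa_+,\kappa_+,\dots)$ and $\omega'=(k_0',\kappa_+,\kappa_+,\dots)$. By \eqref{eq:D},
\[
\Delta=1+w_{k_0'}-w_{k_0}+O(\delta).
\]
So $\Delta$ changes sign as $k_0'$ runs through this range, and its increments are $O(b)$. Choose $k_0'$ with $|\Delta|\lesssim b$. Then $v_3=(k_0)$ and $v_4=(k_0',\kappa_+)$ form a state of order $3$, with an absolute constant $R\ge C_2$.

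Iterate Lemma~\ref{lem:step}, and let $\bar v_j=v_j^p$ be the word adjusted at step $j$. The words $\bar v_j$ of each parity are nested, so they define sequences $\omega,\omega'$. By (S3) and Lemma~\ref{lem:shift}(a), $|\Delta(\omega,\omega')|\lesssim b^{j/2-1}$ for every $j$. Hence $\Delta(\omega,\omega')=0$. \qed

The words $\bar v_j$ satisfy (S2), because their last symbols are within a factor $1+O(b^{1/5})$ of $\kappa_\pm$ or $k_0$. They satisfy (S1) with an absolute constant $R'$. We take $\eps$ so small that Lemma~\ref{lem:step} also applies with the constant $2R'$.

\subsection{Proof of Proposition~\ref{prop:unfold}}
In this proof constants may depend on the family. Let $d\ge1$ be the order of the zero of $\Delta_\lambda(\omega,\omega')$ at $\lambda_0$, and put $\ell=|\lambda-\lambda_0|$. Let $j$ be the largest integer with $|\Delta_\lambda(\omega,\omega')|\le b^{j/2-3/4}$. Then
\[
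b^{j/2}\asymp\ell^d,\qquad j\asymp|\log\ell| .
\]
Let $I$ be the real interval of radius $\ell^{1/2}$ centered at $\lambda_0$. By Lemma~\ref{lem:width}, the widths of $\bar v_j$ and $\bar v_{j+1}$ vary on $I$ by a factor $\exp O(j\ell^{1/2})\le2$. Therefore these words form, at the parameter $\lambda$, a state of order $j$ with constant $2R'$.

Iterating Lemma~\ref{lem:step} at $\lambda$ gives a pair $(\tilde\omega,\tilde\omega')$ with $\Delta_\lambda=0$. Its sequences begin with $\bar v_j$ and $\bar v_{j+1}$, except possibly for their last symbols. By Lemma~\ref{lem:shift}(a),
\[
Z=\Delta(\tilde\omega,\tilde\omega')-\Delta(\omega,\omega')=O(\ell^d)\quad\text{on } I .
\]
By Proposition~\ref{prop:basic}, each derivative of $Z$ near $\lambda_0$ is bounded independently of the sequences. The interpolation inequality on $I$ gives
\[
\sup_I|Z'|\lesssim\ell^{-1/2}\sup_I|Z|+\ell^{(2d-1)/2}\sup_I|Z^{(2d)}|\lesssim\ell^{d-1/2}.
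\]
On the other hand, $|\partial_\lambda\Delta_\lambda(\omega,\omega')|\asymp\ell^{d-1}$. Hence $\partial_\lambda\Delta_\lambda(\tilde\omega,\tilde\omega')\ne0$ when $\ell$ is small. \qed

\appendix

\section{Splitting estimates for the restricted 3-body problem}\label{app:split}

We complete the proof of Proposition~\ref{prop:kepler}. Define
\[
a_1=\frac{\sqrt\pi}{2\sqrt2}\,\mu(1-\mu)(1-2\mu)J^{-1/2}e^{-J^3/3},\qquad
a_2=8\sqrt\pi\,\mu(1-\mu)J^{3/2}e^{-2J^3/3},
\]
and
\[
M(x)=a_1\sin x+a_2\sin2x,\qquad \eps=\max_{[0,\pi/2]}M\asymp a_1+a_2 .
\]
Then $\log(1/\eps)\asymp J^3+|\log\mu|$ and $\eps\gtrsim\mu e^{-2J^3/3}$. Let $(r_h,y_h,\alpha_h)(s)$ be the Keplerian parabola with $G=1$ and pericenter at $s=0$. We use the following result, which is Theorem 2.1 in the arXiv version of \cite{GMS}.

\begin{thm}\label{thm:gms}
Fix a suitable $s_*>0$. For $J$ large and all $\mu\in(0,1/2]$, consider the outgoing branches of $W^u(O)$ and $W^s(O)$ at $r=J^2r_h(s_*)$ and $\phi=\phi_0$. Their radial momenta differ by
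\[
\pm\frac{J}{y_h(s_*)}\Big(M\big(\phi_0-\alpha_h(s_*)+J^3s_*\big)+O(J^{-1/2}\eps)\Big).
\]
\end{thm}

The origin of $\phi$ may have to be shifted by $\pi$ to match the convention of \cite{GMS}. This preserves the reversibility.

\subsection{The splitting at pericenter}
Put $\mathcal E=E^u-E^s$ on $\mathcal U$, so that $f=\mathcal E(0,\cdot)$. Both graphs are invariant under \eqref{eq:ode}. Hence, along a real or complex orbit in the graph of $E^u$,
\[
\frac{d\mathcal E}{du}=A(E^u)-A(E^s)-\partial_tE^s\,\big(B(E^u)-B(E^s)\big)=O(J^{-7})\,\mathcal E .
\]
Along such an orbit, over a segment of $\mathcal U$, we therefore have
\begin{equation}\label{eq:transport}
\mathcal E(u,t)=(1+O(J^{-4}))f(x),\qquad t=x+u+O(1/J),
\end{equation}
where $x$ is the value of $t$ at $u=0$.

Let $z^u$ and $z^s$ be the two points compared in Theorem~\ref{thm:gms}, and put $d=E(z^u)-E(z^s)$. They have the same $r$, $\phi$ and $\mathcal J$, so $G(z^u)-G(z^s)=d$. At both points $E$ and $G-J$ are $O(J^{-6})$. It follows that
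\[
d=(1+O(J^{-3}))\,J^{-1}y_h(s_*)\,\big(y(z^u)-y(z^s)\big).
\]
Near these points, at fixed $r$, the derivatives of $u$ and $\vartheta$ with respect to $E$ and $G$ are $O(J^5)$, by the scaling in Lemma~\ref{lem:domain}. So the coordinates $(u,t)$ of $z^u$ and $z^s$ differ by $O(J^5d)$. Since $|\nabla E^s|\lesssim J^{-6}$, the value of $\mathcal E$ at $z^u$ is $(1+O(1/J))d$.

The same derivative bounds give $u=J^3s_*+O(1/J)$ and $\vartheta=\alpha_h(s_*)+O(1/J)$ at $z^u$. The argument of $M$ in Theorem~\ref{thm:gms} is thus $u-t+O(1/J)=-x+O(1/J)$. By \eqref{eq:transport}, for real $x,u,t$,
\begin{equation}\label{eq:real}
f(x)=\pm M(x)+O(J^{-1/2}\eps),\qquad |\mathcal E(u,t)|\lesssim\eps .
\end{equation}
We take $\varphi_0=\pm M/\eps$, with the sign in \eqref{eq:real}.

\subsection{Extension to complex phases and Jacobi constants}
A complex extension in $J$ for each fixed mass is also obtained in \cite{GK}. We need an estimate uniform in $\mu$, and we derive it from \eqref{eq:real} by harmonic majorization.

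\begin{lem}\label{lem:harm}
Let $\psi$ be holomorphic on $|z|\le R$, with $R\ge10$. Suppose that $|\psi|\le e^{m_1R}$ on this disc and that $|\psi(s)|\le e^{m_2|s|}$ for real $s$. Then
\[
|\psi(z)|\le C(m_1,m_2)\,R^{Cm_2|z|}\qquad\text{for } |z|\le3 .
\]
\end{lem}

\begin{proof}
Apply the maximum principle to $\log|\psi|$ on the half disc that contains $z$. The harmonic measure of the semicircle is $O(1/R)$. On the diameter, harmonic measure is dominated by the Poisson kernel of the half plane. The integral of $|s|$ against this kernel over $[-R,R]$ is $O(1+|z|\log R)$.
\end{proof}

Replace $J$ by $J'=J+\zeta J^{-2}$, and let $R=c_1J^3$ with $c_1$ small. For $|\zeta|,|u|\le R$ and real $t$, the function $\mathcal E$ is holomorphic and $O(\mu)$. For real $\zeta$ we have $\eps(\mu,J')\lesssim\eps e^{3|\zeta|}$.

Apply Lemma~\ref{lem:harm} in the variable $\zeta$ to each of the two estimates in \eqref{eq:real}. For complex $|\zeta|\le\zeta_0$ and real $x,u,t$ we get
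\[
|f\mp M|\lesssim\eps J^{-1/2+C\zeta_0},\qquad |\mathcal E(u,t)|\lesssim\eps J^{C\zeta_0},
\]
where $M$ is evaluated at $J'$.

Next apply the lemma in the variable $u$, with $m_2=0$. The second bound extends to complex $|u|\le3$, still with $t$ real. Given $|\im x|\le2$, follow the orbit in \eqref{eq:transport} along imaginary values of $u$ until $t$ is real. This gives
\[
|f(x)|\lesssim\eps J^{C\zeta_0}\qquad\text{for } |\im x|\le2 .
\]
By the three lines theorem, $|f\mp M|\lesssim\eps J^{-1/4+C\zeta_0}$ for $|\im x|\le1$. Choose $\zeta_0$ with $C\zeta_0\le1/8$. Since $a_i(J')=a_i(J)e^{-i\zeta}(1+O(J^{-3}))$ for the indices $i=1,2$, this proves (K1) and (i).

\subsection{Dependence on the mass ratio}
The function $f$ is holomorphic in $|\mu|\le1$ and is $O(|\mu|)$. Hence replacing $\mu$ by $(1+\zeta)\mu$ multiplies $f$ by $1+\zeta$, up to an error $O(\mu^2)$. Since $\eps\gtrsim\mu e^{-2J^3/3}$, this proves (ii).

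For (iii), put $\alpha_i(\mu')=a_i(\mu')/\eps$, where $\eps$ is evaluated at $\mu$, and put $\Gamma=J^2e^{-J^3/3}$. Then
\[
(1-2\mu')\,\alpha_2(\mu')\asymp\Gamma\alpha_1(\mu').
\]
Let $\mu_1$ be the largest $\mu'<\mu$ with $|\alpha_1(\mu')-\alpha_1(\mu)|=s_0$. If $\alpha_1(\mu)>s_0$, it exists because $\alpha_1\to0$ as $\mu'\to0$. Otherwise $\alpha_2(\mu)\ge1/2$, so $1-2\mu\lesssim\Gamma$ and $\alpha_1(1/4)\gtrsim1/\Gamma$, and again it exists.

On $[\mu_1,\mu]$ the function $\alpha_1$ is bounded. Where $1-2\mu'\ge\Gamma^{1/2}$, we have $\alpha_2\lesssim\Gamma^{1/2}$. Where $1-2\mu'\le\Gamma^{1/2}$, the function $\alpha_2$ is constant up to a factor $1+O(\Gamma)$. So $\alpha_2$ varies by $O(\Gamma^{1/2})$ on the whole interval. Applying (K1) at each $\mu'$ now gives (iii). \qed

\section{The Kepler map of the Sitnikov problem}\label{app:sit}

The Hamiltonian is $y^2/2-(z^2+\varrho_e(t)^2)^{-1/2}$, where $\varrho_e=1/2+O(e)$ is even and $2\pi$-periodic. Write it as $E-U$, with
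\[
E=y^2/2-1/s,\qquad s=(z^2+1/4)^{1/2}.
\]
We identify $(z,y)$ with $(-z,-y)$. Let $u$ be the time since $z=0$ along the flow of $E$, and let $T(E)$ be the time between two crossings. Put $\rho=1+|u|^{2/3}$.

For $s\ge1$ substitute $s=(1-\cos\nu\xi)/\nu^2$, with $\nu^2=-2E$. Then $du/d\xi=s^2/z=s+O(1/s)$. On the scaled complex polydiscs used in Lemma~\ref{lem:domain} it follows that
\[
u=\frac{\nu\xi-\sin\nu\xi}{\nu^3}+O(1).
\]
In particular $T(E)=2\pi(-2E)^{-3/2}+O(1)$ in a sector around the negative axis, and Cauchy estimates give the corresponding formula for $T'$. The proof of Lemma~\ref{lem:domain} now shows, for large $|u|$, that $z^2$ is holomorphic on the same polydiscs in $(u,E)$, with $|s|\asymp\rho$. For bounded $u$ this follows by compactness.

Hence $|U|\lesssim|e|\rho^{-3}$ for small complex $e$, and \eqref{eq:ode} holds with $e$ in place of $\mu$. The arguments of Section~\ref{sec:kepler} apply for $\re T$ large, with $|e|$ in place of the small factors $J^{-1}$ and $J^{-4}$. They give \eqref{eq:F}, (K2) and (K3).

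The odd function $f$ is holomorphic in $e$. The Melnikov computation of \cite{GP}, also recorded in \cite[Lemma B.1]{GMP}, gives $f(x)=\sigma_0e\sin x+O(e^2)$ with $\sigma_0\ne0$. So the return map to $\{z=0\}$ is a Kepler map of type $(\pm\sin,|\sigma_0|e,O(e))$. Replacing $e$ by $(1+\zeta)e$ gives $\varphi=(1+\zeta)\varphi_0+O(e)$, as in Proposition~\ref{prop:kepler}(ii).

The proofs of Theorems~\ref{thm:main} and~\ref{thm:dim}, and of the first two items of Theorem~\ref{thm:res}, now give Theorem~\ref{thm:sit}. \qed

\end{document}
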